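\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{On the generic uniqueness of decompositions of 3-tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the uniqueness of the decomposition of a generic complex $a\times b\times c$ tensor of rank $r$. We show that in all but finitely many balanced formats the decomposition is unique whenever $r(a+b+c-2)\le abc-2$. It is also unique when $r(a+b+c-2)=abc-1$, except possibly for an explicit set of formats which is finite for each value of the smallest dimension. The main tool is the theory of vector bundles on an elliptic curve.
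\end{abstract}

\section{Introduction}

A matrix of rank at least two has infinitely many shortest decompositions into rank one terms. A $3$-tensor usually has only one, and most applications of tensor rank rely on this. The basic question is how far uniqueness extends.

Let $3\le a\le b\le c$. A sum of $r$ rank one tensors in $\C^{a\times b\times c}$ depends on $r(a+b+c-2)$ parameters. Call $r$ \emph{subgeneric} if this number is less than $abc$. Following \cite{Fr}, call $r$ \emph{small} if these sums form a set of dimension $r(a+b+c-2)$. Call $r$ \emph{identifiable} if a generic such sum determines its $r$ summands. In the notation of \cite[\S4]{Fr} this means $N(r,a,b,c)=r!$. The format is \emph{balanced} if $c\le(a-1)(b-1)+1$. In the other formats $r$ is identifiable exactly when $r\le(a-1)(b-1)$ \cite{BCO}.

Friedland conjectured that subgeneric ranks are small \cite[Conjecture 5.2]{Fr}; see also \cite{AOP}. It is expected, more strongly, that in balanced formats they are identifiable, except for
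\[(a,b,c;r)=(3,4,4;5),\ (4,4,4;6),\ (3,6,6;8).\]
Chiantini, Ottaviani and Vannieuwenhoven verified this by computer for $abc\le15000$ \cite{COV}. General bounds were given in \cite{Kru,Str,CO,BCO}. Massarenti and Mella proved that $r$ is identifiable if $r+1$ is small \cite{MM}. This can be combined with the known small ranks \cite{Str,Lic,AOP,BC}. However, it cannot reach the largest subgeneric rank unless $a+b+c-2$ divides $abc$, even if one grants Friedland's conjecture.

The object of this paper is the following result.

\begin{theo}\label{main}
There are absolute constants $b_0,K_1$ with the following property. Let $3\le a\le b\le c$ be a balanced format with $b\ge b_0$, and let $r$ be subgeneric. Then $r$ is small. Furthermore $r$ is identifiable, except possibly when
\begin{equation}\label{exc}
r(a+b+c-2)=abc-1\quad\text{and}\quad K_1a\le b\le c\le a+b-2 .
\end{equation}
\end{theo}

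Only finitely many balanced formats have $b<b_0$, and \eqref{exc} forces $b\le a^3$. We have not computed $b_0$. Our proof gives a value far beyond the range of \cite{COV}. Thus finitely many formats, and the case \eqref{exc}, remain undecided.

The paper is organized as follows. \S2 gives a criterion for identifiability. \S3 treats the formats with comparable dimensions, by letting points collide. \S4 places the first factors of the summands on an elliptic curve and describes a degeneration of the resulting vector bundle. \S5 applies it when $a$ is much smaller than $b$, and \S6 when $c$ is much larger than $a$ and $b$. \S7 completes the proof. The appendix, \S8, collects the facts on vector bundles that we use.

\section{Basic notions and preliminary results}

Let $A,B,C$ be complex vector spaces of dimensions $a,b,c$, and let $Y=\bP A\times\bP B$. Put
\[g=a-2,\quad m=a+b-2,\quad n=m+c,\quad u=ab-r,\quad e=u-m,\]
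\begin{equation}\label{delta}
\delta=abc-rn=cu-rm=re-(r-c)u=ce-(r-c)m .
\end{equation}
If $r$ is small, or identifiable, then so is $r-1$. So we assume throughout that
\[1\le\delta\le n+1 .\]
In a balanced format $abc/n\le(a-1)(b-1)+1$. Hence $r\le(a-1)(b-1)$, that is $e\ge1$.

A \emph{configuration} consists of $r$ points $p_i=x_i\otimes y_i\otimes z_i$. Put $w_i=x_i\otimes y_i$. For a general configuration the $w_i$ are linearly independent, and their span meets $Y$ only in the $r$ reduced points $w_i$. This is the trisecant lemma; see \cite{CC}. If $r\le c$, this span is the span of the slices of $\sum p_i$, so $r$ is identifiable and small. From now on $r>c$.

Let $\cS$ be the space of trilinear forms which are singular at all the $p_i$. It is the annihilator of the sum of the \emph{tangent spaces}
\[A\otimes y_i\otimes z_i+x_i\otimes B\otimes z_i+x_i\otimes y_i\otimes C .\]
Always $\dim\cS\ge\delta$. By Terracini's lemma, $r$ is small if and only if equality holds for some configuration. The next criterion is a variant of those in \cite{CO} and \cite[\S2]{COV}.

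\begin{prop}\label{crit}
Suppose that some configuration has $\dim\cS=\delta$ and satisfies one of the following.
\begin{enumerate}
\item[(i)] The differentials at $w_1$ of the bilinear forms $H(\cdot,\cdot,z)$, for $H\in\cS$ and $z\in C$, span the cotangent space of $Y$.
\item[(ii)] Some $H\in\cS$ has a nondegenerate Hessian at $p_1$.
\end{enumerate}
Then $r$ is identifiable.
\end{prop}

\begin{proof}
The hypotheses are open. So they hold at every $p_i$, together with the trisecant lemma, on a dense open set $\Omega$ of configurations. Fix one of these, and let $Z\subset Y\times\bP C$ be the common singular locus of $\cS$. Replacing $p_i$ by a nearby point $q\in Z$ keeps us in $\Omega$ and does not change $\cS$. The tangent space of $Z$ at $q$ lies in the kernel of all the Hessians. By (i) or (ii) it projects to zero in $Y$. So the components of $Z$ through $p_i$ are contracted in $Y$. Let $\Sigma\subset Y$ be the finite set of images of all contracted components.

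Let the configuration and $\cT=\sum\lambda_ip_i$ be general. Since $r$ is small, every decomposition of $\cT$ lies in $\Omega$, and by Terracini's lemma it has the same $\cS$. So it projects to a linearly independent $r$-subset $\Sigma'\subset\Sigma$, and $\cT\in\langle\Sigma'\rangle\otimes C$. There are finitely many $\Sigma'$ and $\lambda$ is general. Hence all $w_i$ lie in $\langle\Sigma'\rangle$, and the trisecant lemma gives $\Sigma'=\{w_1,\dots,w_r\}$. The third factors are then determined linearly.
\end{proof}

\section{Three comparable dimensions}

\begin{theo}\label{comparable}
Fix $K$. If $c\le Ka$ and $a$ is large enough, then the hypotheses of Proposition \ref{crit} hold.
\end{theo}

We split $C$ into blocks, as in \cite{Str,AOP}. Let $V=A\otimes B\otimes C'$. A \emph{translate} of a subspace of $V$ is its image under an element of $\mathrm{GL}(A)\times\mathrm{GL}(B)\times\mathrm{GL}(C')$. A \emph{fibre} is a subspace $x\otimes y\otimes C'$. The first lemma is the stationarity argument of \cite{BC}, for several types of subspaces.

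\begin{lemma}\label{stat}
Let $O_1,\dots,O_q$ be general translates of subspaces from a list of $\tau$ subspaces of dimension at most $D$. If $\sum\dim O_i+(\dim O_1+1)\tau D<\dim V$, then $O_1\cap\sum_{i>1}O_i=0$.
\end{lemma}

\begin{proof}
Add to $\sum_{i>1}O_i$ a further $k$ general translates of each subspace on the list. Let $I_k$ be the intersection of this sum with $O_1$. Then $I_k=I_{k+1}$ for some $k\le\dim O_1$. So $I_k$ does not change when one summand is replaced by a new general translate. Hence $I_k$ lies in the intersection of all general sums of this shape. That intersection is a proper invariant subspace of the irreducible module $V$, so it is zero.
\end{proof}

\begin{lemma}\label{block}
Fix $D\ge1$, then a small $\epsilon>0$, and let $a$ be large. Let $a-1\le\dim A\le a$, $\dim A\le\dim B$ and $\epsilon a\le\alpha=\dim C'\le3\epsilon a$. Let $O_1,\dots,O_q$ be general translates of subspaces from a list of six, each of dimension at most $Da$. Suppose that $O_2,\dots,O_q$ include at least $a^2/D$ fibres and at least $\alpha a/D$ tangent spaces, and that $\sum\dim O_i\le\dim V$. Then:
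\begin{enumerate}
\item The sum of the $O_i$ is direct.
\item Suppose that the sum is not $V$. Let $O^+\supset O_1$ have dimension at most $Da$, and let $\mathcal U\subset(O^+/O_1)^*$ be nonempty and Zariski open, both being translated along with $O_1$. Then some functional vanishing on all the $O_i$ restricts to an element of $\mathcal U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $j=\lceil40D^2\rceil$, $s=\lceil\alpha a/D\rceil$ and $t=sj$. For small $\epsilon$ we have $t\le a^2/(2D)$ and $j\alpha\le Da$. Form $s$ groups, each consisting of the tangent space $T$ at a point $x\otimes y\otimes z$ and of $j$ fibres $x_\nu\otimes(y+\eta y_\nu)\otimes C'$. As $\eta\to0$ the span of a group tends to the direct sum of
\[T'=T+\textstyle\sum_\nu x_\nu\otimes y\otimes C'\]
and the $j$ lines spanned by the $x_\nu\otimes y_\nu\otimes z$. It suffices to prove both claims in this limit.

Let $U$ be the sum of the spaces $T'$ and the ungrouped $O_i$. This sum is direct, even if $O_1$ is replaced by $O^+$. To see this, use Lemma \ref{stat} with eight types of dimension at most $2Da$. Each remaining fibre is independent of all the other summands, since $t-Da>16(\alpha+1)Da$. Deleting these fibres leaves a codimension of order $a^3$, so the other summands are independent too.

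We must now add one general vector from each of the $t$ spaces $N_\nu=x_\nu\otimes B\otimes z$. These spaces span $V$: as $s\ge\alpha\lceil a/j\rceil$, we may let the $z$ run through a basis of $C'$. By Rado's theorem \cite{Ra}, the rank of the $t$ vectors modulo $U$ is
\[\min_J\Big(t-|J|+\dim\big(U+\textstyle\sum_{\nu\in J}N_\nu\big)/U\Big).\]
This function of $J$ is submodular, so it has a smallest minimizer. It is invariant under permutations of the groups and within the groups. So that minimizer is empty or is everything, and the rank is $\min(t,\dim V/U)=t$. This proves 1.

A general functional $H$ vanishing on the whole sum is nonzero on some $N_\nu$, and by symmetry on each of them. Hence every functional in $U^\perp$ near $H$ vanishes on suitable nearby vectors of the $N_\nu$. Since $U^\perp$ maps onto $(O^+/O_1)^*$, this proves 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparable}]
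Here $r\ge a^2/4$ and $(a-1)(b-1)-r\ge a^2/(5K)$. Fix an integer $l\ge50K^2$ and put $l'=l(l-1)$.

A \emph{cluster} consists of $l$ points $x_p\otimes y_p\otimes(z+\eta z_p)$ with $\eta\to0$. Let $A_0,B_0$ be the spans of the $x_p$ and of the $y_p$. The span of the $l$ tangent spaces tends to the direct sum of
\[O^-=(A_0\otimes B+A\otimes B_0)\otimes z+\textstyle\sum_px_p\otimes y_p\otimes C\]
and the span of the $l'$ \emph{extra vectors} $x_p\otimes y_q\otimes(z_p-z_q)$, $p\ne q$. Form $\lfloor r/(2l)\rfloor$ clusters, and leave the other points, including $p_1$, single. It suffices to verify the hypotheses of Proposition \ref{crit} for such a limit configuration. Let $\Lambda$ be the annihilator of the spaces $O^-$ and of the tangent spaces at the single points. Then $\cS\subset\Lambda$ is cut out by the extra vectors.

\emph{Step 1: $\dim\cS=\delta$.} Write $C=C_0\oplus\dots\oplus C_t$ with $\epsilon a\le c_k=\dim C_k\le3\epsilon a$, where $l'$ divides $c_k$ for $k\ge1$. For $k\ge1$ let $s_k$ be the least multiple of $l'$ with $s_km\ge c_ku$, and let $s_0=r-\sum_{k\ge1}s_k$. Then $s_k=c_kr/c+O(1)$ for all $k$. Give $s_k$ points a third factor $z\in C_k$, about half of them in clusters.

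For $k\ge1$ take $z_p\in C_0$ in $(s_km-c_ku)/l'$ of the clusters of block $k$. This number is less than $m$, so there are enough clusters. In all other clusters take the $z_p$ in the same block as $z$. All our subspaces now split along the spaces $A\otimes B\otimes C_k$. Their dimensions in block $k\ge1$ add up to $abc_k$, and in block $0$ to $abc_0-\delta$. The single points of the other blocks contribute fibres. So Lemma \ref{block} applies to each block, with $D$ depending only on $K$.

\emph{Step 2: a general $H\in\Lambda$ lies in $\cS$ for some choice of the $z_p$ with $\dim\cS=\delta$.} Fix a cluster. Apply the second part of Lemma \ref{block} to block $0$, with $O_1$ the contribution of this cluster and $O^+=O_1+A_0\otimes B_0\otimes C_0$. The space $O_1$ imposes at most two linear conditions on each covector $H(x_p,y_q,\cdot)$, $p\ne q$, and no condition linking them. So these $l'$ covectors are independent for some $H\in\cS$.

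For general data and general $H\in\cS$ this therefore holds in all clusters. Then the equations $H(x_p,y_q,z_p-z_q)=0$ in the unknowns $z_p$ are linearly independent. So every nearby $H\in\Lambda$ satisfies them for nearby $z_p$.

\emph{Step 3: the Hessians of $\Lambda$.} Put $\bar A=A/x_1$, $\bar B=B/y_1$ and $\bar C=C/z_1$. Project the spaces $O^-$ and the tangent spaces at the single points $p_i\ne p_1$ to $\bar A\otimes\bar B\otimes\bar C$. The dimensions of the images add up to at most
\[abc-l'\lfloor r/(2l)\rfloor\le(a-1)(b-1)(c-1)-a^2 .\]
Split $\bar C$ into blocks, and distribute the clusters and the single points in proportion to their dimensions. Lemma \ref{block} shows that the images are independent.

Hence $\Lambda^\perp$ meets the kernel of the projection in the span of the tangent space at $p_1$ and the vectors
\[x_i\otimes y_i\otimes z_1,\qquad x_i\otimes y_1\otimes z_i,\qquad x_1\otimes y_i\otimes z_i ,\]
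where $z_i=z$ within a cluster. So the Hessians at $p_1$ of the forms in $\Lambda$ are exactly the quadratic forms $P(x,y)+Q(x,z)+R(y,z)$ on $\bar A\oplus\bar B\oplus\bar C$ in which each of $P,Q,R$ vanishes at the other $r-1$ points.

\emph{Step 4: a good Hessian.} If $c>m$, then for general $Q,R$ the induced map $\bar A\oplus\bar B\to\bar C^*$ is injective, which is (i). If $c\le m$, a general $P+Q+R$ is nondegenerate, which is (ii). Indeed the complete tripartite graph on $a-1,b-1,c-1$ vertices is then covered by disjoint edges and at most one triangle.

Fix general $P,Q,R$. It is enough to choose the $r-1$ points, with their cluster pattern, on $P=Q=R=0$ so that they impose independent conditions on each of the three spaces of bilinear forms. Then $P,Q,R$ deform along with the points.

Choose the clusters and single points one after another, first a general $z$ and then general solutions $(x,y)$. At each stage, the forms vanishing at the earlier points make up spaces of dimension at least $a^2/(5K)$. The admissible $x\otimes y$ span a subspace of codimension at most $a+b$, which settles $\bar A\otimes\bar B$. A space of forms on $\bar A\times\bar C$ of dimension greater than $lc$ restricts, at a general $z$, to a space of dimension greater than $l$. So $l$ general points of the hyperplane $Q(\cdot,z)=0$ impose independent conditions on it. The same applies to $\bar B\times\bar C$.

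By Steps 2 and 3, some limit configuration with $\dim\cS=\delta$ satisfies (i) or (ii).
\end{proof}

\section{Tensors and bundles on an elliptic curve}

We refer to \S8 for the terminology and for the facts (A1)--(A4). Let $\Gamma$ be an elliptic curve and $L$ a general line bundle of degree $a$. Identify $A^*$ with $H^0(L)$, so that $\Gamma\subset\bP A$. Take distinct points $x_1,\dots,x_r\in\Gamma$.

Given nonzero $y_i\in B$, let $E\supset B\otimes\cO$ be the sheaf of $B$-valued functions with at most a simple pole at each $x_i$, with residue proportional to $y_i$. We call $E$ the \emph{modification} of $B\otimes\cO$ along the $y_i$. It has rank $b$ and determinant $\cO(\sum x_i)$, and $y_i\in H^0(E(-x_i))$. The bilinear forms vanishing at all $w_i$ make up $\Hom(E,L)$. For general $x_i,y_i$ the bundle $E$ is general, by (A2).

More generally, a \emph{pointed bundle} is any bundle $E$ of rank $b$ and determinant $\cO(\sum x_i)$, with sections $y_i\in H^0(E(-x_i))$. For $h\in\Hom(E,L)$ put
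\[d_ih=\big(h|_{x_i},\,h(y_i)\big)\in(E^*\otimes L)_{x_i}\oplus H^0(L(-x_i)).\]
The two components satisfy one compatibility condition at $x_i$. It defines a space $T_i^*$ of dimension $m$. If the pointed bundle comes from a configuration, then $T_i^*$ is the cotangent space of $Y$ at $w_i$ and $d_ih$ is the differential of $h$.

In a configuration, moving one $y_i$ changes $E$. The next lemma removes this dependence.

\begin{lemma}\label{limit}
Let $(E,x_i,y_i)$ be a pointed bundle, and let $F\subset E$ be a subbundle with $\deg F<b$. Suppose that all slopes of $F$ lie strictly between $1$ and $\mu(E/F)$, and that $y_i\in H^0(F(-x_i))$ for all $i$. Then $(E,x_i,y_i)$ is a specialization of pointed bundles that come from configurations.
\end{lemma}

Thus an open property which holds for $(E,x_i,y_i)$ holds for a general configuration with $x_i\in\Gamma$.

\begin{proof}
Keep $F$ fixed. The extension class extends along any deformation of $Q=E/F$, and the $y_i$ extend along any motion of the $x_i$. So we may assume that $x_i$, $y_i$ and $Q$ are general, subject to the condition on the determinant.

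Let $G$ be the kernel of the surjection $H^0(F)\otimes\cO\to F$, so that $G_x=H^0(F(-x))$. Let $Q_1$ be the modification of $G$ along the vectors $y_i\in G_{x_i}$. Then $\det Q_1=\det Q$ and $\rank Q-\rank Q_1=j$, where $j=b-\deg F\ge1$. The bundle $G$ is a subsheaf of a trivial bundle of the same rank, so $Q_1$ is general by (A2).

We claim that there is an exact sequence $0\to\cO^j\to Q\to Q_1\to0$. Start with a general $Q$ and a general $j$-dimensional subspace $V\subset H^0(Q)$. By (A2), $Q'=Q/(V\otimes\cO)$ is general. The transpose of $\Ext^1(Q',V\otimes\cO)\to\Ext^1(Q,Q)$ has as its kernel the endomorphisms of $Q$ which preserve $V$. By (A1) these are the scalars. So with $Q'$ fixed we obtain all deformations of $Q$ with fixed determinant. Hence $(Q,Q')$ is a general pair with equal determinants, which proves the claim.

The bundle $G^*$ is generated by its sections and has no trivial summand, so $H^1(G^*)=0$. Hence $G\to Q_1$ lifts to $Q$. We get a map $\bar\phi:G\oplus\cO^j\to Q$ whose determinant has simple zeros at the $x_i$, where its kernel is spanned by a vector $(y_i,y_i')$.

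Put $B=H^0(F)\oplus\C^j$. Since $\Ext^1(F,Q)=0$ and $H^1(F)=0$, the map $\bar\phi$ is induced by a map $\phi_1:B\otimes\cO\to E$. Let $\phi_0$ be evaluation on $H^0(F)$ and zero on $\C^j$, and let $\phi_t=\phi_0+t\phi_1$. Then
\[\det\phi_t=t^{\rank Q}\big(\det\bar\phi+O(t)\big).\]
So for small $t\ne0$ the determinant has simple zeros $x_i(t)\to x_i$, with kernel vectors $y_i(t)\to(y_i,y_i')$. Thus $\phi_t$ presents $E$ as the modification along the $y_i(t)$. The sections $\phi_t(y_i(t))$ tend to $y_i$.
\end{proof}

\section{One small dimension}

\begin{theo}\label{short}
There is $K_1$ such that $r$ is small whenever $b\ge K_1a$. Moreover the hypotheses of Proposition \ref{crit} then hold, possibly after exchanging $B$ and $C$, unless $\delta=1$ and $c\le m$.
\end{theo}

The dimension counts in this section and the next are modelled on those for general representations of quivers \cite{Sch,CB}.

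\begin{lemma}\label{local}
Let $F'$ be a general bundle of rank $\rho$ and degree $d'$, with $g<d'<\rho g$. Let $L'$ be a line bundle of degree $g$, and put $\lambda=\min(\rho-1,d'-g)$. The nonzero $f\in\Hom(F',L')$ for which $H^0(F')\to H^0(L')$ has corank at least $\kappa\ge1$ form a set of codimension at least $\kappa\lambda$.
\end{lemma}

\begin{proof}
A $\kappa$-dimensional space of functionals killing the image lies in $H^0(L')^*=\Ext^1(L',\cO)$. It defines an extension $0\to\cO^\kappa\to V\to L'\to0$, and $f$ lifts to $V$. Let $I$ be the image of a lift, of rank $\nu\le\kappa+1$. Its slopes are positive, so $\deg I=h^0(I)$. The map $H^0(I)\to H^0(L')$ has rank at most $g-\kappa$, and its kernel has dimension at most $\nu-1$. Hence $\deg I\le g-\kappa+\nu-1$. In particular all slopes of $I$ are less than $g$.

By (A3) the quotients $I$ of $F'$ depend on at most $\rho\deg I-\nu d'$ parameters. Also $\dim\Hom(I,L')=\nu g-\deg I$. Subtracting from $\dim\Hom(F',L')=\rho g-d'$ leaves
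\[(\rho-1)(g-\deg I)+(\nu-1)(d'-g)\ge\kappa\lambda .\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
Implied constants are absolute, and $o(1)$ refers to $b/a\to\infty$, uniformly in $a$ and $c$.

Let $E'$ be the modification of $C\otimes\cO$ along general $z_i$, and let $\psi:C\to H^0(E')$ be the inclusion. For a configuration with $x_i\in\Gamma$,
\begin{equation}\label{S}
\cS=\{f\in\Hom(E\otimes E',L):\ f(y_i,z_i)=0\text{ in }H^0(L(-2x_i))\text{ for all }i\}.
\end{equation}
Indeed a trilinear form $H$ extends to $E\otimes E'$ exactly when $H(x_i,y_i,\cdot)=0$, $H(x_i,\cdot,z_i)=0$, and the section $H(\cdot,y_i,z_i)$ of $L$ vanishes twice at $x_i$. Formula \eqref{S} and condition (i) make sense for any pointed bundle.

Put $\mu=r/c$ and $\sigma=a-\mu$. For a bundle $V$ let
\[\chi_V=\chi(V^*\otimes E'^*\otimes L)=c(\sigma\rank V-\deg V).\]
Then $\chi_E=rg+\delta$, $1<\mu\le\sigma+O(a/b)$ and $r=(1-o(1))\sigma b$.

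\emph{Step 1: blocks.} We take $E$ to be a direct sum of one or two general bundles, called blocks. A block $V$ has rank $\beta$ and carries $s$ of the sections $y_i$. We arrange that $\chi_V=sg+\delta_V$ with $\delta_V\ge1$.

If $c\ge m+3$ or $\delta=1$, use the single block $V=E$.

Otherwise $c-b\le a$ and $\delta\ge2$, and we use two blocks. Suppose first that $a\ge4$. The numbers $\gamma=\gcd(r,c,g)$ and $\gcd(r,b,g)$ divide $\delta=abc-r(b+c+g)$. They cannot both equal $\delta$, since $\delta^2$ would then divide $\delta$. So assume $\gamma<\delta$, exchanging $B$ and $C$ if necessary; the estimates above remain true. We can choose $\beta=b/2+O(a)$ and $\deg V$ so that $\chi_V\equiv\gamma\pmod g$. Put $\delta_V=\gamma$. Changing $\deg V$ by $g$ changes $s$ by $c$, so we can arrange $|s-r/2|\le c/2$. The second block has the complementary invariants. In both blocks $s/r\ge1/4-o(1)$.

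If $a=3$, then $g=1$ and there is no congruence. Take $\beta=\lfloor b/2\rfloor$, $\delta_V=\lfloor\delta/2\rfloor$ and again $|s-r/2|\le c/2$.

\emph{Step 2: a subbundle in each block.} Choose integers $\rho,d$ with $\beta-O(a)\le d<\beta$ and
\[c(\sigma\rho-d)=\chi_V+\tau,\qquad0<\tau\le c .\]
Then $\rho=\beta/\sigma+O(a)$. Let $F$ be general of rank $\rho$ and degree $d$. Let $V$ be a general extension of a general bundle $Q$ by $F$. Since $\chi_Q=-\tau$, we have $1<\mu(F)<\sigma<\mu(Q)$. So $V$ is general by (A2), and $H^1(V^*\otimes E'^*\otimes L)=0$. Also the restriction
\[\Lambda=\Hom(V\otimes E',L)\longrightarrow\Lambda_F=\Hom(F\otimes E',L)\]
is injective. Take the $y_i$ of this block to be general in $H^0(F(-x_i))$. Lemma \ref{limit} applies to the sum of the bundles $F$. So it suffices to verify our claims for this pointed bundle.

For $f\in\Lambda_F$ put $f_i=f(\cdot,z_i)\in\Hom(F(-x_i),L(-2x_i))$. This space has dimension
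\[h=\rho(a-1)-d=\rho(\mu-1)+\chi_F/c .\]
Let $J=\lceil\chi_F/h\rceil-1$, so that $J<c$. For $j<c$, the quotient of $E'$ by $j$ of the subbundles $z_i\cO(x_i)$ is a general modification of $\cO^{c-j}$ at $r-j$ points. It is therefore semistable. By (A1), any $J$ of the maps $f\mapsto f_i$ are jointly surjective on $\Lambda_F$, and any $\min(J+2,c)$ of them are jointly injective. We have $s\ge\min(J+2,c)$. For one block this is because $s=r>c$, and for two blocks because $J=o(r)$.

\emph{Step 3: an inequality.} Let $\lambda=\min(\rho-1,d-\rho-g)$. We claim that
\begin{equation}\label{room}
J\lambda>s+\tau\qquad\text{or}\qquad\lambda\ge h .
\end{equation}
Let $a\ge4$. Then $\lambda=\rho-O(1)$. Since $Jh\ge sg+\tau-h$,
\[h(J\lambda-s-\tau)\ge s(g\lambda-h)-\tau(h-\lambda)-h\lambda .\]
Here
\begin{align*}
g\lambda-h&=\beta(1-1/\sigma)+O(a),\\
\tau(h-\lambda)&\le r\big(\rho\max(0,1-2/\mu)+O(a)\big),\\
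h/r&\le(\beta/b)(\mu-1)/\sigma^2+o(1).
\end{align*}
Divide by $r\beta/\sigma$ and use $\mu\le\sigma+o(1)$ and $\sigma\ge2-o(1)$. We obtain the lower bound
\[\frac sr(\sigma-1)-1+\frac2\sigma-\frac\beta b\,\frac{\sigma-1}{\sigma^2}-o(\sigma).\]
For one block the main term is at least $\sigma-9/4+2/\sigma$. For two blocks it is at least $(\sigma^3-5\sigma^2+6\sigma+2)/(4\sigma^2)$. On $\sigma\ge2$ both exceed a positive constant times $\sigma$. This proves \eqref{room} for $a\ge4$.

Let $a=3$. Then $h=2\rho-d$, $d=\sigma\rho-O(1)$ and $2\sigma-3>3(c-b+1)/n$. So $\lambda\ge h$ unless $c-b=O(1)$. Reducing $2b$ and $2c$ modulo $n$ gives, for every $a$,
\begin{equation}\label{cong}
4\delta\equiv a\big(g^2-(c-b)^2\big)\pmod n .
\end{equation}
If $a=3$ and $c-b=O(1)$, the right side is bounded and less than $4$. Hence $\delta\ge n/4-O(1)$, and $\delta_V\ge\beta/2-O(1)$. In this case $h=\beta/3+O(1)$, $\lambda=h+O(1)$ and $J=O(1)$. So
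\[J\lambda\ge s+\tau+\delta_V-h-O(1)>s+\tau .\]

\emph{Step 4: the count.} Let $\cS_V\subset\Lambda$ be the space of solutions of the $s$ equations $f(y_i,z_i)=0$. Its dimension is at least $\delta_V$. Let $f$ be a general solution for general data. The data form an irreducible family which is symmetric in the $s$ indices. So the corank $\kappa$ of $f_i$ on global sections does not depend on $i$, and neither does the vanishing of $f_i$. By Step 2 no $f_i$ is zero.

Suppose $\kappa\ge1$. Lemma \ref{local} excludes the case $\lambda\ge h$. In the other case of \eqref{room}, the same lemma and Step 2 put $f$ in a subset of $\Lambda$ of dimension at most $\chi_F-J\kappa\lambda$. This subset does not depend on the $y_i$. Each such $f$ imposes $s(g-\kappa)$ conditions on the $y_i$. Hence
\[\dim\cS_V\le\chi_F-J\kappa\lambda-s(g-\kappa)=\delta_V+\tau-\kappa(J\lambda-s)<\delta_V ,\]
a contradiction.

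So $\kappa=0$. The pairs $(f,(y_i))$ then form a vector bundle over an open subset of $\Lambda$. It follows that $\dim\cS_V=\delta_V$, and that the general solution is a general element of $\Lambda$. Summing over the blocks, $\dim\cS=\delta$. So $r$ is small.

\emph{Step 5: condition (i).} Exclude the case $\delta=1$, $c\le m$. We claim that in each block
\[c-1\ge\beta+g\qquad\text{and}\qquad r>\deg(V^*\otimes L).\]
For two blocks, $\beta=(1/2+o(1))c$ and the degree is $(1/2+o(1))r$. For one block, $c>m$, the degree is $u$, and $m(r-u)=(c-m)u-\delta>0$.

By (A2), a general $f:E'\to V^*\otimes L$ is therefore surjective, with a semistable kernel of positive degree. So it maps $H^0(E')$ onto $\Hom(V,L)$. The space $T_1^*$ splits according to the blocks, and $d_1$ maps $\Hom(V,L)$ onto the summand of $V$. For the fibre at $x_1$ this holds because $\mu(V)<a-1$. If $V$ carries $y_1$, it holds for the remaining $g$ dimensions because the equations in Step 4 are independent.

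By Step 4, $\psi$ and $f$ are general and independent of each other. So we may fix $f,x_1,y_1,\psi(z_1)$ and move $\psi$ freely on a complement of $z_1$. The summand has dimension at most $\beta+g\le c-1$. Hence $d_1f\psi$ maps $C$ onto it. This is (i).
\end{proof}

\section{One large dimension}

\begin{theo}\label{long}
There is $K_2$ such that the hypotheses of Proposition \ref{crit} hold whenever $b\le K_1a$, $c\ge K_2a$ and $a$ is large enough.
\end{theo}

Put $W=(A\otimes B)/\langle w_1,\dots,w_r\rangle$, of dimension $u$. Let $T_i\subset W$ be the image of the tangent space of $Y$ at $w_i$. Then
\[\cS=\{\phi\in\Hom(W,C^*):\ \phi(T_i)\subset z_i^\perp\text{ for all }i\}.\]
Call a nonzero subspace $U\subset W$ \emph{special of type $(w,k)$} if it has dimension $w$, is spanned by the $U\cap T_i$, and has an image of dimension $k<e$ in each $W/T_i$. Put $c'=r-c$.

\begin{lemma}\label{count}
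Let the $y_i$ be general, and let the $x_i$ be general in $\bP A$ or in $\Gamma$. Suppose that $\dim T_i=m$, and that for each type which occurs the special subspaces form a family of dimension less than $rk-c'w$. Then $\dim\cS=\delta$ and (i) holds for general $z_i$.
\end{lemma}

\begin{proof}
Let $\phi\in\cS$ be general. By symmetry $d=\dim(T_i\cap\ker\phi)$ does not depend on $i$. Let $U$ be the span of these intersections, and put $w=\dim U$, $k=w-d$. The pairs $(\phi,(z_i))$ depend on at least $rc+\delta$ parameters. For fixed $U$ they depend on at most $(u-w)c+r(c-m+d)$ parameters. If $d=0$, both claims follow.

Suppose $d>0$. If $k=e$, then $\phi(W)=\phi(T_i)\subset z_i^\perp$ for all $i$, so $\phi=0$. Hence $U$ is special. By the count above it moves in a family of dimension at least $wc-rd=rk-c'w$, a contradiction.
\end{proof}

For $x_i\in\Gamma$ let $\cG=E^\sharp$ be the transform in (A4). It has rank $v=u-b=g+e$ and degree $u$, and $\cG_x=\Hom(E,L(-x))^*$. For general $E$ it is general and $H^0(\cG)=W$. Put
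\[N_i=\ker d_i=\{h\in\Hom(E,L(-x_i)):\ h(y_i)=0\}.\]
Then $W/T_i=N_i^*$ is a quotient of the fibre $\cG_{x_i}$. Note that $u\le(K_1+2)v$ for large $a$.

We shall apply Lemma \ref{limit} to $F=M_1\oplus\dots\oplus M_\rho$, where $\rho\ge2$ and $M_q$ is a line bundle of degree $l_q\ge4$. Indices $q$ are taken modulo $\rho$. Divide the indices $i$ into $\rho$ groups of nearly equal size. For $i$ in group $q$ take $y_i=s_i+ts_i'$, with general $s_i\in H^0(M_q(-x_i))$ and $s_i'\in H^0(M_{q+1}(-x_i))$. Let $D_i\in|M_q(-x_i)|$ be the divisor of $s_i$. The equation $h(y_i)=0$ forces $h|_{M_{q+1}}$ to vanish on $D_i$, and then determines $h|_{M_q}$. So as $t\to0$ the space $N_i$ tends to
\begin{equation}\label{N}
\{h\in\Hom(E,L(-x_i)):\ h|_{M_q}=0,\ \ h|_{M_{q+1}}\text{ vanishes on }D_i\}.
\end{equation}
In both applications $\Hom(E,L(-x_i))\to\Hom(F,L(-x_i))$ is onto and $l_q+l_{q+1}<a$. So these spaces have dimension $e$, and hence $\dim T_i=m$ for general configurations on $\Gamma$.

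\begin{lemma}\label{div}
Let $M,N$ be line bundles of degrees $l-1\ge3$ and $h\ge l$. Let $I\subset H^0(N)^*$ be a subspace of dimension $\iota$. For $D\in|M|$ let $k(D)$ be the dimension of the image of $I$ in $H^0(N(-D))^*$.
\begin{enumerate}
\item For general $D$, either $k(D)=\min(\iota,h-l+1)$, or $k(D)=\iota-1$ and $2\iota\ge h-l+2$.
\item The set where $k(D)$ is at least $j$ below its general value has codimension at least $j/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=I^\perp$. If $D$ imposes $\varrho$ conditions on $V$, then $k(D)=\iota-l+1+\varrho$. The first $l-2$ points of $D$ can be chosen freely. If $\varrho$ drops by $j\ge1$, then at least $j-1$ of them are base points of the nonzero system cut out by the earlier ones. So the codimension is at least $\max(1,j-1)$, which gives 2.

For general $D$, either $\varrho=\min(\dim V,l-1)$, or $\varrho=l-2<\dim V$. In the second case let $D'$ be a general effective divisor of degree $l-3$. The map given by $V(-D')$ factors through the double cover given by $|M(-D')|$. So $2(\dim V(-D')-1)\le\deg N(-D')$. Equality would make $N(-D')$ a power of $M(-D')$ with exponent at least two, which fails for general $D'$. The strict inequality is $2\iota\ge h-l+2$.
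\end{proof}

\begin{proof}[Proof of Theorem \ref{long}]
Fix a small $\epsilon>0$, depending on $K_1$. We verify the hypothesis of Lemma \ref{count} in three cases.

\emph{Case 1: $e=1$.} Take the $x_i$ general in $\bP A$. A special subspace lies in $\bigcap T_i$, so we show that this intersection is zero.

Otherwise choose a general line $\langle\xi\rangle$ in it, and let $P\subset A\otimes B$ be its preimage. As the data vary, the derivative of $P$ sends $w_i$ into $T_i/\langle\xi\rangle$. So $P$ depends on at most $r(m-1)+m<rm$ parameters. Hence the $w_i$ move in $\bP P\cap Y$, and by symmetry this set contains a curve through each $w_i$. Its hyperplane section consists of the $r$ reduced points $w_i$. So by symmetry the curve is either a rational normal curve of degree $r$ or a union of $r$ lines.

Rational curves of total degree $r$ in $Y$, with $r$ marked points, depend on at most $r(b+1)+a+b<rm$ parameters. This excludes the first possibility. In the second, $\xi$ lies in the image of $x_i\otimes B$ for all $i$, or in the image of $A\otimes y_i$ for all $i$. In the former case specialize the $x_i$ to $\Gamma$. We get a nonzero section of the semistable bundle $\cG$ with $r>u/v$ zeros, which is impossible. The latter case is excluded in the same way, with $A$ and $B$ exchanged.

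\emph{Case 2: $2\le e\le\epsilon a$.} Take $\rho=2$, $l_1+l_2=a-e$ and $|l_1-l_2|\le1$. Let $E$ be a general extension by $F$ of a general bundle of rank $b-2$ and slope $a-1$. Then $E$ is general by (A2), and $\cG_x=(M_1^\sharp)_x\oplus(M_2^\sharp)_x$ for general $x$. Use the spaces \eqref{N}.

Fix $U\subset H^0(\cG)$ of dimension $w\ge1$. By semistability it generates a subsheaf of rank at least $wv/u$. So its image in one of the two summands of a general fibre has dimension at least $wv/(2u)$. Apply Lemma \ref{div}, in which now $h-l+1=e\ge2$. For $i$ in one of the two groups, and general $x_i,D_i$, the image of $U$ in $N_i^*$ has dimension at least
\begin{equation}\label{exp}
\min\big(e,\ wv/(4u)\big).
\end{equation}
So failure of this bound for every $i$ imposes at least $\lfloor r/2\rfloor$ conditions on the data.

If $w\le\lceil4eu/v\rceil$, then $U$ depends on at most $wu<\lfloor r/2\rfloor$ parameters, since $\epsilon$ is small. So for general data each such $U$ attains \eqref{exp} for some $i$. Larger $U$ do so as well, by passing to a subspace. This property is open, so it holds for a general configuration on $\Gamma$.

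A special subspace therefore has $k\ge wv/(4u)$. By \eqref{delta}, $c'<re/u\le\epsilon r$. Hence $rk-c'w>wu$, as required.

\emph{Case 3: $e\ge\epsilon a$.} Fix a small $\epsilon'>0$ depending on $\epsilon$ and $K_1$, and then a large $K_2$. Put $\eta=\lfloor\epsilon'a\rfloor$. Choose $v'\in\{v-\eta,v-3\eta\}$ whose remainder modulo $a-5$ is not in the open interval $(0,\eta)$. Put
\[\rho=\lceil v'/(a-5)\rceil,\qquad h=\lfloor v'/\rho\rfloor,\qquad l=a-1-h,\qquad v_0=v-\rho h .\]
By \eqref{delta}, $u\le2b^2/K_2+2$, so $2\le\rho\le\eta/5$. It follows that
\[l\ge4,\qquad h\ge l+2,\qquad\rho l\le a-5-\eta+5\rho<b,\qquad\eta\le v_0\le4\eta .\]
Take all $l_q=l$, and $E=F\oplus Q$ with $Q$ general. Then $E^\sharp=\cG_0\oplus\cG_1\oplus\dots\oplus\cG_\rho$. Here $\cG_0=Q^\sharp$ has rank $v_0$ and slope $\mu_0=1+(b-\rho)/v_0$. For $q\ge1$, $\cG_q=M_q^\sharp$ has rank $h$ and slope $\mu_1=1+1/h$. Put
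\[\theta=\frac{l-1}h,\qquad\omega=\frac{r(1+\theta)}{\rho(\mu_0-\mu_1)}=\frac{rg}{(v-v_0)(\mu_0-\mu_1)} .\]
The ratio $\omega/(\epsilon'c)$ lies between two positive constants depending only on $K_1$. By \eqref{delta}, $c'b/u\ge\epsilon c/(4K_1+8)$. So our choice of constants gives
\begin{equation}\label{omega}
\omega\ge4a,\qquad c'b\ge u(\omega+m).
\end{equation}

For a subsheaf $I$ of a bundle $V$ write $\Delta(I)=\mu(V)\rank I-\deg I$. We claim the following for a general configuration on $\Gamma$. If $I\subset\cG$ has rank $\iota$ and nonnegative degree, and every map $I_{x_i}\to N_i^*$ has rank at most $k$, then
\begin{equation}\label{stable}
rk\ge\iota re/v-\omega\Delta(I).
\end{equation}
Quot schemes are proper, so this property is open. We prove it for $E=F\oplus Q$ and the spaces \eqref{N}.

Filter $I$ so that its graded pieces are subsheaves $I_q\subset\cG_q$, of ranks $\iota_q$. Write $\Delta_q=\Delta(I_q)\ge0$. The rank of $I_{x_i}\to N_i^*$ is at least the sum of the ranks for the pieces. Suppose first that $I_{q+1}$ is a fixed subbundle and that $i$ is in group $q$. For general $D_i$, the first part of Lemma \ref{div} shows that $I_{q+1}$ contributes at least $(1-\theta)\iota_{q+1}$. Here we use $(h-l+2)(l-1)\ge2h$.

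By (A3), such subbundles depend on at most $h\Delta_{q+1}$ parameters. The $D_i$ are independent. So by the second part of Lemma \ref{div}, for any subbundle the shortfalls from this bound add up to at most $2h\Delta_{q+1}$. Passing to a subsheaf of colength $j$ lowers the sum of all the ranks by at most $j$, and raises $\Delta$ by $j$. Hence, for $i$ in group $q$,
\[k\ge\iota-\iota_q-\theta\iota_{q+1}-\zeta_i,\qquad\text{where }\zeta_i\ge0\text{ and }\textstyle\sum_i\zeta_i\le2a\sum_q\Delta_q .\]
Average within each group, and add with weights $r/\rho$. Since $\omega\ge4a$, we get
\[rk\ge r\iota-\omega(\mu_0-\mu_1)(\iota-\iota_0)-\omega\textstyle\sum_q\Delta_q=(r-\omega\mu_0)\iota+\omega\deg I .\]
For $I=E^\sharp$ and $k=e$ this is an equality. So $r-\omega\mu_0=(re-\omega u)/v$, and \eqref{stable} follows.

Now let $U$ be special of type $(w,k)$, and let $I\subset\cG$ be the subsheaf it generates. By (A1), $I=I'\oplus\cO^\nu$, where $I'$ has positive slopes. Put $d'=\deg I'=h^0(I')$ and $U'=U\cap H^0(I')$. Then $w'=\dim U'=w-\nu$. Since $U$ is spanned by the $U\cap T_i$, it is spanned by $U'$ and $\nu$ vectors, each lying in some $T_i$. By (A3), such subspaces depend on at most
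\begin{equation}\label{family}
v\Delta(I')+w'(d'-w')+\nu m
\end{equation}
parameters. On the other hand $re>c'u$ and $\Delta(I)=\Delta(I')+\nu u/v$. So \eqref{stable} gives
\[rk-c'w>(c'-\omega)\Delta(I')+c'(d'-w')+\nu\,\frac{c'b-\omega u}{v}.\]
By \eqref{omega}, $c'\ge\omega+u$ and $c'b-\omega u\ge mv$. So the right side is at least \eqref{family}.
\end{proof}

\section{Generic uniqueness}

\begin{proof}[Proof of Theorem \ref{main}]
If $b\ge K_1a$, use Theorem \ref{short}. Otherwise $a>b_0/K_1$ is large. Use Theorem \ref{long} if $c\ge K_2a$, and Theorem \ref{comparable} with $K=K_2$ if not. In each case $r$ is small, and outside \eqref{exc} Proposition \ref{crit} applies. If the largest subgeneric rank satisfies \eqref{exc}, the next one has $\delta=n+1$ and is covered.
\end{proof}

\begin{corol}
Fix $a\ge3$. In all but finitely many balanced formats $a\le b\le c$, every subgeneric rank is identifiable.
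\end{corol}

\begin{proof}
In case \eqref{exc} we have $0\le c-b\le g$. By \eqref{cong}, $n$ divides $a(g^2-(c-b)^2)-4$. This number is not zero, since that would require $a=4$ and $(c-b)^2=3$. Hence $b\le n\le a^3$.
\end{proof}

Real points are Zariski dense, so we also obtain the form of the result used in applications.

\begin{corol}
Let $(a,b,c;r)$ be as in Theorem \ref{main} and not as in \eqref{exc}. Let the entries of $x_i,y_i,z_i$, $i=1,\dots,r$, be independent real Gaussian variables. With probability one, $\sum_ix_i\otimes y_i\otimes z_i$ has no other decomposition into $r$ rank one tensors, real or complex.
\end{corol}

\section{Appendix: Vector bundles on an elliptic curve}

The \emph{slope} of a bundle $V$ on $\Gamma$ is $\mu(V)=\deg V/\rank V$, and $\chi(V)=\deg V$. The bundle is \emph{semistable} if no subsheaf has larger slope. The sheaves of given rank and degree form a smooth irreducible stack of dimension $0$, and the word \emph{general} refers to it. Our references are \cite{At} for bundles on $\Gamma$ and \cite{HL} for deformations and Quot schemes.

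\medskip\noindent\textbf{(A1)} Every bundle is a direct sum of semistable ones, whose slopes are called its \emph{slopes}. Duals and tensor products of semistable bundles are semistable. If all slopes are positive, then $H^1=0$. If all are negative, then $H^0=0$. If all exceed $1$, the bundle is generated by its sections. A bundle generated by its sections is the sum of a trivial bundle and one with positive slopes. A general bundle is a sum of pairwise nonisomorphic stable bundles of the same slope. If this slope is at least $1$, its sections span the general fibre.

\medskip\noindent\textbf{(A2)} Let $F$ be a subsheaf of a semistable bundle $E$ whose slope exceeds all slopes of $F$. Then a general extension by $F$ of a general sheaf with the invariants of $E/F$ is a general bundle. Conversely, a general map from $F$ to a general bundle with the invariants of $E$ has a general cokernel. Indeed these extensions form an irreducible family. The cokernel can be deformed arbitrarily because $\Ext^2$ vanishes on a curve. The middle term can be deformed arbitrarily because $\Ext^1(F,E)=0$. In particular a general modification of $\cO^j$ at $j$ or more points is general.

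Similarly, let $F,Q$ be general bundles with $\mu(F)<\mu(Q)$, and let $0\to F\to E\to Q\to0$ be a general extension. Then $E$ is general, since $\Ext^1(F,Q)=0$ lets the subbundle follow any deformation of $E$. The pair $(E,Q)$ is also general, since $\Ext^1(E,Q)=0$ lets the surjection follow any deformation of the pair.

\medskip\noindent\textbf{(A3)} In a general bundle $V$, the subsheaves $I$ of given rank and degree form a family of dimension at most
\[\chi(I,V/I)=\rank I\,\deg V-\deg I\,\rank V .\]
Indeed this is the dimension of the stack of pairs $I\subset V$, and the stack of the bundles $V$ has dimension $0$. The bound holds for every stable bundle, since stable bundles with the same invariants differ by a twist.

\medskip\noindent\textbf{(A4)} Let $\deg L=a$, and let all slopes of $V$ be less than $a-1$. Define the bundle $V^\sharp$ by
\[0\to V\otimes L^{-1}\to\Hom(V,L)^*\otimes\cO\to V^\sharp\to0 .\]
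Its fibre at $x$ is $\Hom(V,L(-x))^*$. It has rank $(a-1)\rank V-\deg V$ and degree $a\rank V-\deg V$. This operation is induced by an autoequivalence of the derived category of $\Gamma$ of Fourier--Mukai type \cite{Mu,ST}. So it takes general bundles to general bundles, and stable bundles to stable bundles.

\end{document}
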